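# The critical temperature of a dilute hard sphere gas among random cylinders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the condensation temperature of a 3D hard sphere Bose gas outside a quenched random set of hard cylinders. The thermodynamic limit is taken before the dilute limit. If the geometry is fixed in units of the healing length and excludes a fraction $\phi$ of the volume, then $T_c/T_{c0}\to(1-\phi)^{-2/3}$, however narrow the pores. We prove Bose–Einstein condensation below this temperature and exponential decay of the density matrix above it. The law is compared with published Monte Carlo data.

---

Measurements on dilute helium in Vycor [1] raised the question of how quenched disorder moves the Bose–Einstein transition. Gordillo and Ceperley [2] simulated up to 182 hard spheres among random cylinders. After correcting the density for the excluded volume, they found $T_c$ close to the ideal gas value. Later perturbative [3] and numerical [4] work on random potentials found a reduction of $T_c$, and at low density the gas is expected to break into disconnected lakes [5].

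Rigorous results are scarcer. Without disorder there are upper bounds on $T_c$ [6,7]. Recent preprints [8] prove condensation of dilute hard spheres at a small positive temperature, without locating the transition. Among random obstacles, condensation has been proved for interactions that weaken as the system grows [9]. Here we turn the observation of Ref. [2] into a two-sided asymptotic law for the infinite disordered system.

Our long-distance step averages over the unpredictable paths of Ref. [10] and takes a second moment, following Refs. [11,12] and, for the Bose gas, Ref. [8]. The detours combine ideas from Refs. [13,14], and the normal phase is treated as in Ref. [6]. The new ingredients are a criterion that fills rare large pores up to the transition, and an exact reduction of their coupling to a matrix permanent.

Let $\mathcal O$ be a union of three families of infinite cylinders of radius $d$, parallel to the coordinate axes. We assume:

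- **(H1)** The three cross sections are independent random sets of non-overlapping disks. Each has a finite range of dependence, and their laws are invariant under a common square lattice of translations.
- **(H2)** Every square is free of disks with positive probability.
- **(H3)** For some $c,C>0$, any two points $x,y$ at distance at least $C$ from $\mathcal O$ are joined by a curve of length at most $C(1+|x-y|)$ that keeps a distance $c$ from $\mathcal O$.

For example, put a disk in each cell of a square grid independently with probability $p<1$, at a random position bounded away from the cell's sides. The edges of the cubic grid then give (H3), and the excluded fraction $\phi$ can exceed $0.9$.

(H3) also holds whenever parallel axes are at least $25d$ apart, as in a Matérn hard-core process. To see this, put $d'=1.02d$ and use cubes of side $5d'$. At most one axis per family comes within $d'$ of a $3\times3\times3$ block. So the central cube contains a point whose coordinates differ by more than $d'$ from the corresponding coordinates of those axes. Such points in face-adjacent cubes are joined by changing one coordinate at a time.

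We set $\hbar^2/2m=k_B=1$. The spheres have diameter $\sigma$ and mean density $\rho$. The ideal gas condenses at $T_{c0}=4\pi(\rho/\zeta(3/2))^{2/3}$, and the healing length is $\xi_h=(8\pi\rho\sigma)^{-1/2}$. The centers are confined to $\Omega=(0,L)^3\setminus\xi_h\mathcal O$ with Dirichlet conditions.

We use the grand canonical state. For each realization, the chemical potential $\mu$ is chosen to give $\rho L^3$ particles on average. Let $\Gamma_1$ be the one-body density matrix. The fraction of particles in the constant orbital is $f_L=(\rho L^6)^{-1}\iint\Gamma_1$.

**Theorem.** *Fix the law of $\mathcal O$ and the ratio $T/T_{c0}$.*

*(i) Let $T/T_{c0}>(1-\phi)^{-2/3}$ and let $\rho\sigma^3$ be small enough. With probability tending to one as $L\to\infty$, we have $\Gamma_1(x,y)\le CT^{3/2}e^{-c\sqrt T|x-y|}$ for all $x,y$.*

*(ii) Let $T/T_{c0}<(1-\phi)^{-2/3}$ and $\varepsilon>0$. There is $c>0$ such that, for every sufficiently small fixed $\rho\sigma^3$,*
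$$\liminf_{L\to\infty}\ \mathrm{Prob}(f_L\ge c)\ge1-\varepsilon .$$

For the proof we choose units with $T=1$. Let $p_t$ be the heat kernel of $\nabla^2$ and $\rho_c=\sum_{j\ge1}p_j(0)$. Now $\rho$ is a fixed number, and the two cases are $\rho\lessgtr(1-\phi)\rho_c$. After a fixed rescaling of $\mathcal O$, the obstacles are $\xi\mathcal O$ with $\xi=\sigma^{-1/2}$.

By (H1), $|\Omega|/L^3\to1-\phi$ in probability. Until the last step we fix a realization for which this ratio is close to its limit. Throughout, $\sigma$ is small, $L/\xi$ is large, and $o(1)$ refers to $\sigma\to0$. Constants may depend on parameters already fixed, but never on $\sigma$, $L$ or the realization. We put $z=e^\mu$ and assume $\mu\le\kappa\sigma$. The constant $\kappa$ is found after Lemma 3.

First we collect the path integral tools [15]. A *leg* is a path of duration one. Two legs *collide* if they are within $\sigma$ at a common time. The state is a random set $\omega$ of non-colliding legs in $\Omega$, joined into loops. The particles are the starting points of the legs, and $N(g)$ is the sum of $g$ over the particles.

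Let $W^k_{uv}$ be the Wiener measure of mass $p_k(u-v)$, and $W^k_u=\int dv\,W^k_{uv}$. A *segment* is a string of consecutive legs. Segments are *separated* if they are disjoint and the leg following each belongs to none of them. Cutting out separated segments of lengths $k_1,\dots,k_n$ gives
$$E\sum_{\gamma_1,\dots,\gamma_n}F=\int du\,dv\int m_n(d\omega';u,v)\int\prod_i z^{k_i}W^{k_i}_{u_iv_i}(d\gamma_i)\,\chi F.\tag1$$
Here $\chi$ imposes the walls and hard cores. The measure $m_n$ weights configurations with $n$ open paths from the $v$'s to the $u$'s. Its mass is the $n$-body density matrix, so
$$\Gamma_n(u,v)^2\le\Gamma_n(u,u)\,\Gamma_n(v,v).\tag2$$

Let $n_a$ be the least number of time intervals, covering a leg, on each of which it has diameter at most $a\le1$. The Laplace transform of the exit time from a ball gives
$$W^1_{uv}(n_a\ge m)\le Ce^{-cm^2a^2}\qquad(m\ge Ca^{-2}),\tag3$$
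uniformly in $u,v$. A leg is *tame* if $n_\sigma\le C_0\sigma^{-2}$ and $n_1\le\xi^{1/2}$, with $C_0$ a large constant. Otherwise it is *wild*. Wild legs have weight at most $Ce^{-c\xi}$.

The translations that make two legs collide have volume at most $C\sigma^3(n_\sigma+n'_\sigma)$. This gives two estimates.

**(C1)** Take two legs or half legs, each tame or Brownian. If their relative position, given their shapes, has density at most $D$, they collide with probability at most $C\sigma D$.

**(C2)** Take a Brownian path or bridge of $k$ legs, with drift at most one. Legs $j$ apart collide with probability at most $C\sigma\min(j,k-j)^{-3/2}$. This is (C1) applied to half legs.

For a lower bound, divide space into cells of side $R$, and call a leg *slow* if its diameter is at most $R$.

**(C3)** Suppose a slow leg of $\omega$ starts in the same cell as $J$ other slow legs. A fresh bridge with the same endpoints collides with one of them with probability at least $c_R\sigma J^{1/3}$.

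Indeed, let $\mathcal T$ be the time in $[\frac13,\frac23]$ that the bridge spends in the $J$ disjoint moving balls of radius $\sigma/2$. Then $E\mathcal T\ge c_RJ\sigma^3$. From any position and time, the expected remaining occupation is at most $\int_0^\infty\min(1,CJ\sigma^3s^{-3/2})\,ds\le CJ^{2/3}\sigma^2$. Now use $P(\mathcal T>0)\ge(E\mathcal T)^2/E\mathcal T^2$.

A loop is *short* if it has at most $K_0=\sigma^{-1}\sqrt{\ln(1/\sigma)}$ legs. All other loops, and their legs, are *long*. Let $\nu$ be the measure $\sum_{j\le K_0}(z^j/j)\int_{\mathbb R^3}dx\,W^j_{xx}$, restricted to loops without self-collisions. Let $\Phi(\gamma)$ be the $\nu$-measure of the loops that collide with $\gamma$.

We have $\sum_{j\le K_0}z^jp_j(0)\le\rho_c+o(1)$. Hence $\Phi(\gamma)\le C\sigma k$ if $\gamma$ has $k$ tame legs. Given all other legs, the short loops form a repulsive gas of activity at most $\nu$. So their density in $\Omega$ is at most $\rho_c+o(1)$, and they all avoid $\gamma$ with probability at least $e^{-\Phi(\gamma)}$.

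Put $g_b(x)=e^{-|x/\xi-b|}$ for $b\in\mathbb Z^3$. A ball is *quiet* if at most $B\xi^3$ legs touch it, all of them tame. A family of events has *cost* $\delta$ if any $n$ of them occur together with probability at most $\delta^n$.

**Lemma 1 (no crowding).** *(a) For finite $S\subset\mathbb Z^3$, $E\exp\big(\xi^{-3}\sum_{b\in S}N(g_b)\big)\le e^{C|S|}$.*

*(b) Given $R'\ge1$ and $\delta>0$, there is $B$ such that, for disjoint balls of radius $R'\xi$, failing to be quiet has cost $\delta$.*

*Proof.* (a) Multiply the fugacity by $e^{V(x)}$, where $V=\theta\xi^{-3}\sum_Sg_b\le\sigma$ and $0\le\theta\le1$. Split this factor equally between the two legs meeting at $x$, so that (1) and (2) persist. By integration over $\theta$, it suffices to show $I=EN(g)\le C\xi^3$ in these states, for each $g=g_b$.

Take $k=\lceil1/\sigma\rceil$ and
$$X=k\,E\sum_{\text{long legs}}g(\text{start})\,P(\text{a fresh bridge collides with another leg}).$$
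Each long leg is the $i$th leg of one $k$-segment, for each $i\le k$. Apply (1) and exchange that leg with the fresh bridge, which preserves the Wiener measure. The new segment has collisions, all involving leg $i$. At most two indices have this property. Therefore
$$X\le C\iint\Gamma_1(u,v)\int W^k_{uv}(d\gamma)\max_\gamma g\le CI,$$
by (2) and $\max_\gamma g\le\sqrt{g(u)g(v)}\,e^{\operatorname{diam}\gamma/\xi}$.

Short loops contribute at most $C\xi^3$ to $I$. By (1) and (2), long legs that are not slow contribute at most $I/2$ if $R$ is large. For a cell with $n\ge1$ slow long legs, $n(n-1)^{1/3}\ge D^{1/3}(n-D-1)$ for every $D>0$. So (C3) gives $X\ge c_RD^{1/3}(I/2-C_D\xi^3)$. A large $D$ proves the claim.

(b) Part (a) controls the particle numbers in slightly enlarged balls. It remains to treat wild legs. Let $r\le Cn_1$ count how many of $n$ given balls a leg touches, and put $F=\sigma^{-r}1(\text{wild},\,r\ge1)$. Let $F_{QQ'}$ be the supremum of $\int F\,dW^1_{uv}$ over $u,v$ in unit cubes $Q,Q'$. By (3), $\sum F_{QQ'}\le ne^{-c\xi}$.

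Expand $\prod_{\rm legs}(1+F)$ and drop the collisions of the tagged legs. With $Z$ the partition function, each term is bounded by
$$\prod_i zF_{Q_iQ_i'}\cdot Z^{-1}\operatorname{Tr}\Big[\prod_i a^\dagger(1_{Q'_i})\,e^{-(H-\mu N)}\prod_i a(1_{Q_i})\Big].$$
On the hard-core Fock space, $\|a(1_Q)\|^2\le C\sigma^{-3}$. Thus $E\prod(1+F)\le\exp(C\sigma^{-3}ne^{-c\xi})\le e^n$. So wild legs touch all $n$ balls with probability at most $(e\sigma)^n$. ∎

We record a consequence. For each $b\in S$, specify a class of segments of fixed length, which may depend on the remainder $\omega'$. Suppose that its $z^kW^k_{uv}$-measure is at most $\epsilon\xi^{-3}g_b(u)g_b(v)$ for all $\omega'$. Then (1), (2) and Lemma 1(a) give
$$E\,\#\{\text{separated tuples, one from each class}\}\le(C\epsilon\xi^3)^{|S|}.\tag4$$

Next we locate the chemical potential. For $k=\lceil\tau/\sigma\rceil$ define the *gain*
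$$A_\tau=z^k\int W^k_0(d\gamma)\,1(\gamma\text{ tame, without self-collisions})\,e^{-\Phi(\gamma)}.$$
It involves no obstacles, and we will not need to evaluate it.

**Lemma 2 (long loops force a large gain).** *Given $n_0>0$, there is $\tau\ge1$ such that $A_\tau>100$ whenever the mean number of long legs is at least $n_0L^3$.*

*Proof.* Put $k_1=\lceil1/\sigma\rceil$ and $k'=k+2k_1$. We use segments made of a *core* of $k$ legs between two *buffers* of $k_1$ legs. Call a slow long leg *useful* if both of the following hold.

1. Another slow long leg, its partner, starts in the same cell and is not within $k'$ steps of it along a loop.
2. The $k'$ legs before and after it stay within $R'\xi$ of its start, and the ball of radius $6R'\xi$ about that point is quiet.

On average, at most $CR^{-1/2}L^3$ long legs are not slow or lie in cells with fewer than $R^{5/2}$ slow long legs. By (1) and (2), the mean number of pairs of long legs sharing a cell and within $k'$ steps is at most
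$$CL^3\sum_{j\le k'}z^j\min(1,R^3j^{-3/2})\le CL^3(R^2+o(1)).$$
So slowness or condition 1 fails for at most $CR^{-1/2}L^3$ legs, with $C$ independent of $\tau$. Fix $R$ to make this at most $n_0L^3/4$. Given $\tau$, Eqs. (1), (2) and Lemma 1 provide $R'$ and $B$ for which condition 2 fails for at most $n_0L^3/4$ legs.

Place each useful leg at each of the $k$ core positions. Require a fresh bridge to be tame and to collide with the partner. By (C3), the total weight satisfies
$$X\ge c_R\,\tau n_0L^3.\tag5$$

Now apply (1) and exchange the two legs as before. Let $\omega_0$ be the part of $\omega'$ outside short loops. Exactly one core leg $i$ collides with $\omega_0$, so each configuration is counted once. The other core legs avoid $\omega'$ and each other. The core is tame and lies well inside a ball of radius $4R'\xi$ about $u$ that is quiet for $\omega_0$.

Drop the constraints on the buffers and integrate them out. The core then has measure at most $C\xi^{-6}dx\,W^k_x$, and $|u-v|\le3R'\xi$. By (2), any set of cores with $dx\,W_x^k$-measure $o(\xi^3)$ contributes $o(L^3)$. We discard two such sets.

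The first consists of cores in which one leg collides both with $\omega_0$ and with another core leg. By (C2) and then (C1), its measure is at most $C\sigma k\cdot\sigma B\xi^3$.

For the second, call a loop *small* if it is tame and has at most $\xi^{1/4}$ legs. Let $\Psi$ be the $\nu$-measure of the small loops that collide with the core and either collide with $\omega_0$ or lie within $2\xi^{3/4}$ of $\partial\Omega$. Integrating over translations of the core,
$$\int dx\,\Psi\le C\sigma k\sum_{j\le\xi^{1/4}}z^jp_j(0)\big(\sigma jB\xi^3+\xi^{11/4}\big)=o(\xi^3).$$
We discard the cores with $\Psi>1$.

For a remaining core, let $\mathcal S$ be the set of small loops colliding with a core leg other than $i$. Then $\nu(\mathcal S)\ge\Phi(\text{core})-o(1)$. Multiply the activity on $\mathcal S$ by $\theta\in[0,1]$. The $\theta$-derivative of the log partition function of the short loops is at least
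$$\int_{\mathcal S}\nu(d\lambda)\,1(\lambda\subset\Omega,\ \lambda\text{ avoids }\omega_0)\,e^{-\Phi(\lambda)}\ge\Phi(\text{core})-2 .$$
So, given $\omega_0$, no loop of $\mathcal S$ is present with probability at most $e^{2-\Phi(\text{core})}$.

The remaining kernel in $(u,v)$ is translation invariant, with integral at most $e^2z^{2k_1}A_\tau$. Hence $X\le(CA_\tau+o(1))L^3$, with $C$ independent of $\tau$. Compare with (5) and take $\tau$ large. ∎

**Lemma 3 (a large gain fills large pores).** *Let $A_\tau\ge100$. There are $R_1\ge1$ and $\eta>0$, depending only on $\kappa\tau$, with the following property. Take cubes $Q$ of half-side $r=R_1\sqrt k$ whose dilates $5Q$ are disjoint and lie in $\Omega$. Call $Q$ empty if no wild long leg touches $3Q$ and fewer than $\eta k^{3/2}/\tau$ long legs start there. Being empty has cost $\sigma$.*

*Proof.* Normalize the measure that defines $A_\tau$. The resulting law has density at most $D=e^{\kappa\tau+1}$ with respect to $W_0^k$, and it is invariant under coordinate reflections. Choose $R_1$ so that the diameter is at most $r$ with probability at least $1/2$.

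From any $x\in Q$, with probability at least $1/16$ a sample has diameter at most $r$ and each coordinate of its displacement points inward. Such a sample stays in $2Q$ and ends in $Q$.

Condition on long loops for which $Q$ is empty. Let $H(x)$ be the probability that a sample from $x$ stays in $2Q$ and collides with them. By (C1), $\int_QH\le C\eta k^{3/2}$. Put $G=\{x\in Q:H(x)\le1/100\}$. The endpoint has density at most $Dk^{-3/2}$. So for small $\eta$ it falls in $Q\setminus G$ with probability at most $1/100$, and $|G|\ge1$. From any $x\in G$, with probability at least $1/25$ a sample stays in $2Q$, avoids the long legs and ends in $G$.

Chain together $m=\lceil10\ln(1/\sigma)\rceil$ pieces, each conditioned on this success. Given the past, each has density at most $25D$ with respect to Wiener measure. Consecutive pieces collide with probability $O(\sigma\sqrt k)$, by (C2). The same bound holds for other pairs by (C1), since the piece before the later one randomizes its position. Thus with probability $1-O(m^2\sigma^{1/2})$ no two pieces collide.

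Averaging over the short loops supplies at least the factors $e^{-\Phi}$ already contained in $A_\tau$. Inserting one such open path in each of $n$ empty cubes therefore gives
$$\big(\tfrac12\,4^m\big)^nP(\text{all empty})\le\iint_{(\prod Q)^2}\Gamma_n\le(C\sigma^{-3}\xi^6)^n.$$
The last bound uses (2) and the hard core. Since $4^m\ge\sigma^{-13}$, the lemma follows. ∎

We can now prove part (i). Fix $\mu_0<0$ with $(1-\phi)\sum_je^{\mu_0j}p_j(0)>\rho$. At $\mu_0$, the bounds stated for short loops hold for all loops. A tame loop of fixed length therefore avoids the others with probability $1-o(1)$. Self-collisions and the layer near $\partial\Omega$ are negligible as well. So the density at $\mu_0$ exceeds $\rho$, and $\mu<\mu_0$. Dropping the constraints on the open path gives $\Gamma_1(x,y)\le\sum_je^{\mu_0j}p_j(x-y)$, which proves (i).

From now on $\rho>(1-\phi)\rho_c$. For small $\tau$ and $\mu=6\sigma/\tau$, (C2) gives $A_\tau\ge e^6(1-C\tau-o(1))\ge100$. Disjoint cubes $5Q\subset\Omega$ then cover at least $(1-\phi)/2$ of the box. Lemmas 1(b) and 3 give a density of at least $c(1-\phi)/\tau$, with $c$ absolute. Choosing $\tau$ small shows that the actual $\mu$ satisfies $\mu\le\kappa\sigma$ for a fixed $\kappa$.

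Short loops carry a density of at most $(|\Omega|/L^3)(\rho_c+o(1))$, which is less than $\rho$ by a fixed amount. So Lemma 2 gives a new $\tau\ge1$ with $A_\tau>100$. We fix this $\tau$ and the corresponding $r\asymp\xi$. A cube that is not empty and is touched by no wild leg then has at least $3\eta_1\xi^3$ long legs starting in $3Q$, for a fixed $\eta_1>0$.

The next task is to couple the filled pores. Divide space into blocks of side $\Lambda\xi$, indexed by sites $s\in\mathbb Z^3$, where $\Lambda$ is a large multiple of the lattice period. A site is *open* if its block contains a cylinder-free cube of half-side $\max(5r,C\xi)$, with $C$ from (H3). Choose one such cube, with center $c_s$, and let $Q_s$ be the concentric cube of half-side $r$.

Sites are *adjacent* if $0<\|s-s'\|_\infty\le6$, so each has $\Delta=13^3-1$ neighbors. For adjacent open sites, fix a route from $c_s$ to $c_{s'}$ by (H3). For $s=s'$ the route is constant. Let $U_s$ be a ball of radius $C_1\Lambda\xi$ that contains these routes and the neighboring blocks with a margin $\xi$. Let $U_s^*$ be the concentric ball six times as large. We use only *interior* sites, those with $U_s^*$ inside the box.

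Put $K=3\lceil t/\sigma\rceil$ with $t$ small, $d_0=\xi^{1/100}$ and $d_1=\xi^{1/10}$. For $u\in4Q_s$ and $v\in4Q_{s'}$, the *probe* from $u$ to $v$ is $h+\beta$. Here $\beta$ is a Brownian bridge from $0$ to $0$ of duration $K$. In three equal times, $h$ runs

1. straight from $u$ to $c_s+y$,
2. along the route translated by $y$,
3. straight from $c_{s'}+y$ to $v$.

The vector $y$ is uniform in a ball of radius $c_0\xi$, with $c_0$ small compared with the clearance in (H3).

For a set $X$ of legs, let $H^+(u;X)$ be the probability that the first third is tame, stays in $5Q_s$ and collides with $X$. Define $H^-(v;X)$ likewise from the last third. Change variables from $(u,y)$ to $(u,y-u)$ and apply (C1). For tame $X$ this gives
$$\int_{4Q_s}H^\pm(u;X)\,du\le Ct|X|.\tag6$$

Consider a long leg starting at $u\in3Q_s$. Let $\gamma$ be the $K$-segment that it begins, ending at $v$. Call the leg *fit* if:

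- $\gamma\subset4Q_s$ and $|u-v|>d_1$;
- at most $\xi^{5/2}$ particles lie within $d_1$ of $\gamma$;
- $H^+(u;\omega\setminus\gamma)\le1/10$ and $H^-(v;\omega\setminus\gamma)\le1/10$.

We will use one rule about costs repeatedly. Suppose each of finitely many kinds of failure has arbitrarily small cost on well separated sites. Then so does their union, on all sites. To see this, pass to a separated subset and then to its most frequent kind of failure.

**Lemma 4 (many fit legs).** *Given $B$ and $\delta$, the following event at an open interior site has cost $\delta$ if $t$ is small enough: $U_s^*$ is quiet, but fewer than $\eta_1\xi^3$ legs at $s$ are fit.*

*Proof.* Extend $\gamma$ at both ends by buffers of $\lceil t_0/\sigma\rceil$ legs, where $t\ll t_0\ll1$. By Lemma 3, it suffices to show that having $\eta_1\xi^3$ unfit legs of either of two kinds has small cost. We check the hypothesis of (4) for each kind, with $b$ the lattice point nearest to $c_s/\xi$.

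In the first kind, the extended segment leaves $4Q_s$. The Gaussian bound on its diameter gives an $\epsilon$ that tends to zero with $t_0$.

In the second kind, it stays in $4Q_s$. Segments tagged at other sites are then too far away to matter. Fix $\omega'$, of which at most $B\xi^3$ legs touch $U_s^*$, all tame. Integrating out the buffers bounds the measure of $\gamma$ by $C_{t_0}\xi^{-6}du\,W^K_u$. We estimate each way of being unfit.

- By (6), $H^\pm(\cdot\,;\omega')>1/20$ contributes $C_{t_0}Bt$ to $\epsilon$.
- The event $|u-v|\le d_1$ contributes $o(1)$.
- The $d_1$-neighborhood of $\gamma$ has mean volume at most $CKd_1^3=o(\xi^{5/2})$, and the extended segment has only $O(\xi^2)$ legs. So the particle count contributes $o(1)$.
- Take a buffer leg and a probe leg that are $j$ and $j'$ steps from their common endpoint $u$ or $v$. As in (C2), they collide with probability at most $C\sigma(1+j+j')^{-3/2}$. The sum is $O(\sigma^{1/2})$, so $H^\pm(\cdot\,;\text{buffers})>1/20$ contributes $o(1)$.

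Thus $\epsilon$ is arbitrarily small for both kinds.

Now suppose that each of $n$ sites has $\eta_1\xi^3$ such segments, and choose one uniformly at each site. A segment fails to be separated from at most $C/\sigma=o(\xi^3)$ others. So with probability at least $1/2$, at least half of the chosen segments are separated. By (4), the event has probability at most $2^{n+1}(C\epsilon/\eta_1)^{n/2}$. ∎

We now build a set of connections that can be rewired freely. Mark each leg independently with probability $q=M_1\xi^{-3}$. A *strand* is a $K$-segment with these properties:

- its first leg is marked, and the next $K$ legs along the loop are not;
- it starts, at its *head*, in some $4Q_s$;
- it ends, at its *tail*, in $4Q_{s'}$, with $s'$ equal or adjacent to $s$;
- it is tame and lies in $U_s$.

Strands are separated. Let $\mathcal P$ be the set of all heads and tails. A strand is *isolated* if it keeps a distance $d_0$ from the other points of $\mathcal P$. Cut out all isolated strands and call the remainder $\mathcal E$. It determines $\mathcal P$, and it has free heads $u_i$ and free tails $v_j$.

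Let $\mathcal A_{ij}$ be the set of $K$-leg paths in $\Omega$ from $u_i$ to $v_j$ that have the geometry of an isolated strand and collide neither with themselves nor with $\mathcal E$. Put $w_{ij}=W^K_{u_iv_j}(\mathcal A_{ij})$. Refilling $\mathcal E$ with such paths, marked in the same pattern, creates no other strand and leaves $\mathcal P$ unchanged. So, given $\mathcal E$, a matching $\pi$ and its paths have weight $\prod_i1_{\mathcal A_{i\pi(i)}}dW^K$, subject only to mutual avoidance.

Call a free head or tail at $s$ *regular* if:

- $U_s$ is quiet for $\mathcal E$ and contains at most $\ln(1/\sigma)$ points of $\mathcal P$;
- no other point of $\mathcal P$ is within $d_1$ of it;
- its value of $H^\pm(\cdot\,;\mathcal E)$ is at most $1/10$.

A *regular pair* is a regular head and a regular tail at equal or adjacent sites. For small $t$, every regular pair satisfies
$$c\,\xi^{-3}\le w_{ij}\le C\xi^{-3}.\tag7$$

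The upper bound is the heat kernel bound. For the lower bound we show that the probe lies in $\mathcal A_{ij}$ with probability at least $1/2$.

Its outer thirds hit $\mathcal E$ with probability at most $1/5$. Its middle third does so with probability at most $CBt$, by (C1) and the randomness of $y$. Self-collisions, wild legs and $\max|\beta|>c_0\xi$ have total probability at most $Ct+o(1)$. With probability $1-o(1)$, its first and last $d_1$ legs stay within $d_1/2$ of the ends. The other legs come within $d_0$ of a given point with probability at most $Cd_0^3d_1^{-1/2}=C\xi^{-1/50}$. These bounds add up to less than $1/2$.

For fixed $y$, the probe is a Cameron–Martin shift of the bridge from $u_i$ to $v_j$, with energy at most $C\Lambda^2/t$. The Cauchy–Schwarz inequality then gives the lower bound in (7).

For each regular pair not used by $\pi$, draw an independent *ghost* from $W^K(\cdot\,|\mathcal A_{ij})$. Every regular pair now carries a *candidate* path, real or ghost. Reveal the strands that occupy non-regular pairs. A regular head is *clean* if none of its candidates collides with a candidate or revealed strand that has a different head and a different tail. This property does not depend on which candidates are real.

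Put $G_{ss}=\Delta$, $G_{ss'}=1$ for adjacent sites, and $G_{ss'}=0$ otherwise. Declare each real candidate with a clean head *active*, independently, with probability $\vartheta G_{ss'}\xi^{-3}/w_{ij}$. By (7), a small constant $\vartheta$ keeps this probability between a positive constant and one. Reveal which real candidates are inactive.

Let $\mathcal D$ consist of $\mathcal E$, the candidates and everything revealed. Cleanliness removes all remaining hard-core constraints. So, **given $\mathcal D$, the active matching has weight exactly $\prod\zeta_0G_{ss'}$**, where
$$\zeta_0=z^Kq(1-q)^{K-1}\vartheta\xi^{-3}\le C\xi^{-6}.$$
An active strand is *diagonal* if its head and tail are at the same site. A site is *rich* if it has at least $M$ diagonal strands.

**Lemma 5 (most open sites are rich).** *Given $M$, $\delta$ and $\Lambda$, one can choose $B,t,\vartheta,M_1$, in this order, so that failing to be rich has cost $\delta$ on open interior sites.*

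*Proof.* By Lemmas 1(b) and 4, we may assume that $U_s^*$ is quiet and that $s$ has $\eta_1\xi^3$ fit legs. Condition on $\omega$. For large $M_1$, with probability close to one, at least $\eta_1M_1/2$ fit legs are marked and at most $2BM_1$ legs touching $U_s^*$ are marked.

For a given fit leg, at most $K+2\xi^{5/2}$ other legs could, if marked, spoil its pattern or put a point of $\mathcal P$ within $d_1$ of its segment. The mean number of spoiled marked fit legs is at most $B\xi^3q^2(K+2\xi^{5/2})=o(1)$. Each unspoiled one begins an isolated strand with a regular head and tail at $s$.

Only boundedly many candidates and strands can meet those from $s$. Real strands do not collide with each other, so every conflict involves a ghost. By (7), the law of a ghost is at most $C$ times that of a bridge.

Condition on the other path, which is tame and keeps a distance $d_0$ from the ghost's ends. With probability $1-o(1)$, the ghost's first and last $d_0$ legs stay within $d_0/2$ of those ends. By (C1), its other legs collide with that path with probability at most $C\sigma Kd_0^{-1/2}=o(1)$. So all regular heads at $s$ are clean with probability $1-o(1)$.

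For large $M_1$, activation then leaves $M$ diagonal strands with probability close to one. At well separated sites, each of these steps uses disjoint sets of independent variables. ∎

A *layered path* from site $x$ to site $y$ moves between adjacent sites and raises the first coordinate by one at each step. Given the active strands, take any probability law on layered paths from $x$ to $y$ through rich sites. For two independent samples $p,p'$, put
$$\Theta_{xy}=\Delta\,E_{p,p'}(1+\Delta/M)^{|p\cap p'|}.$$
Set $\Theta_{xy}=\infty$ if there is no such path.

**Lemma 6 (coherence).** $\displaystyle\int_{4Q_x}\int_{4Q_y}\Gamma_1\ge c\,\xi^6\,E[1/\Theta_{xy}]$.

*Proof.* Let $\Pi$ be the permanent of the matrix $G$ on the active heads and tails. Let $\Pi_{xy}$ be the same permanent with one head at $x$ and one tail at $y$ deleted. Let $N^+_x$ and $N^-_y$ be the numbers of active heads at $x$ and active tails at $y$.

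Apply the whole construction to configurations with one open path. Include its ends in $\mathcal P$, as a head and a tail left unmatched. Every $\mathcal D$ from a closed configuration occurs again with the same weight, now with one factor $\zeta_0$ fewer. Hence
$$\int_{4Q_x}\int_{4Q_y}\Gamma_1\ge\zeta_0^{-1}E\big[N^+_xN^-_y\,\Pi_{xy}/\Pi\big].\tag8$$

The number $G_{ss'}$ counts the edges of the adjacency graph incident to both $s$ and $s'$. Given the matching, let each active strand choose such an edge, uniformly and independently. Let $\mathbf n=(n_e)$ denote edge occupation numbers.

Let $\mathsf A_x(\mathbf n)$ count the assignments of the heads to incident edges with occupation $\mathbf n$, one head at $x$ being deleted. Define $\mathsf B_y(\mathbf n)$ likewise for tails. Then
$$\Pi_{xy}=\sum_{\mathbf n}\mathbf n!\,\mathsf A_x(\mathbf n)\mathsf B_y(\mathbf n),\qquad \mathbf n!=\prod_en_e!,$$
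and so
$$\sqrt{\Pi_{xy}\Pi_{yx}}\ge\sum_{\mathbf n}\sqrt{(\mathbf n!\,\mathsf A_x\mathsf B_x)(\mathbf n!\,\mathsf A_y\mathsf B_y)} .$$

Given $\mathcal D$, the quantity $\Delta N_x^+N_x^-\mathbf n!\,\mathsf A_x\mathsf B_x/\Pi$ is the expected number of diagonal strands at $x$ whose deletion leaves the occupation $\mathbf n$. Given the matching, let $P^x$ be the law of the occupation after deleting one such strand, with $P^x=0$ if there is none. Average (8) with its version for $(y,x)$, and use the concavity of the geometric mean. This gives
$$\int_{4Q_x}\int_{4Q_y}\Gamma_1\ge(\zeta_0\Delta)^{-1}E\sum_{\mathbf n}\sqrt{P^x(\mathbf n)P^y(\mathbf n)}.\tag9$$

Fix a diagonal strand at $x$ and one at $y$. Draw a path $p$. At each intermediate site, pick one of $M$ fixed diagonal strands uniformly. Compare two operations:

- Delete the strand at $y$, and force each other picked strand onto the next edge of $p$.
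- Delete the strand at $x$, and force each other picked strand onto the previous edge of $p$.

Both give the same law $P^*$ of the occupation.

In either operation, the density relative to independent choices is a product of factors $\Delta\,1(\text{prescribed edge})$. The product of two such densities has mean at most $\Delta$ to the power of the number of shared strands. At a shared intermediate site, the strands agree with probability $1/M$. Passing to occupation numbers can only lower a second moment. Therefore $\sum(P^*)^2/P^x\le\Theta_{xy}$ and $\sum(P^*)^2/P^y\le\Theta_{xy}$. By Hölder's inequality,
$$1=\sum P^*\le\Theta_{xy}^{1/2}\Big(\sum\sqrt{P^xP^y}\Big)^{1/2}.$$
Insert this in (9). ∎

It remains to construct the paths. Because the cylinders are infinite, sites that are not open are correlated along whole lines. We avoid them one coordinate at a time.

**Lemma 7 (detours).** *Suppose that being bad has small cost $\delta$ for the points of $\{0,\dots,n\}\times\{0,1,\dots\}$. There is a function $\ell\ge0$ with increments in $\{-1,0,1\}$ whose graph has no bad point, and which has two further properties.*

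*(a) With probability at least $1-C\delta$, we have $\ell(0)=\ell(n)=0$ and $\max\ell\le n$.*

*(b) For fixed integers $D_j\ge0$ and $0\le\theta\le1$,*
$$E\,e^{\theta\#\{j:\,\ell(j)\ge D_j\}}\le\exp\Big((\theta+C\delta)\sum_j2^{-D_j}\Big).$$

*Proof.* Consider walks that start at height zero. A walk may step straight up from a bad point, or diagonally down from any point of positive height. Let $\ell(j)$ be the greatest height reached in column $j$. Its graph has no bad point, and its increments are as stated.

If $\ell(j)\ge1$, there is a self-avoiding walk to $(j,\ell(j))$ from some $(j_0,0)$. It has $m\ge\ell(j)$ up steps and fewer than $m$ down steps. Call $(j_0,m)$ a *witness*. The walk uses $m$ distinct bad points, in the columns $[j_0-m,j_0+m]$, which include $j$.

Witnesses with disjoint intervals occur together with probability at most $\prod(9\delta)^m$. In particular $\ell$ is finite. Summing over the witnesses whose interval contains $0$ or $n$ gives (a).

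For (b), keep the witnesses whose interval contains some $j$ with $D_j\le m$. By Vitali's lemma, a disjoint subfamily covers, after tripling, all $j$ with $\ell(j)\ge\max(1,D_j)$. A tripled interval has at most $9m$ points. So the expectation is at most
$$e^{\theta\#\{j:\,D_j=0\}}\exp\sum_j\sum_{m\ge\max(1,D_j)}(2m+1)(9e^9\delta)^m .\qquad∎$$

We now average over the disorder too. Well separated cubes along the diagonal of a block are independent, and by (H2) each is free with positive probability. So a site is not open with a probability $\epsilon_1$ that tends to zero as $\Lambda\to\infty$.

Condition on the cylinders parallel to the third axis. Call the column $(j,Y)$ *weak* if its sites fail to be open with conditional probability greater than $\sqrt{\epsilon_1}$. This has probability at most $\sqrt{\epsilon_1}$. By the finite range of dependence, being weak has cost $\epsilon_1^{1/8}$.

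Now take a strictly increasing sequence $Y_j$ with no weak column $(j,Y_j)$. On the surface $\{(j,Y_j,Z)\}$, the other two families enter through the planar blocks $(j,Z)$ and $(Y_j,Z)$. So the dependence on this surface has finite range, and not being open has conditional cost $\epsilon_1^{1/8}$.

Call a site *bad* if it is not open, or is interior and not rich. By Lemma 5, being bad on the surface has an arbitrarily small conditional cost $\delta$. For the atypical realizations set aside earlier, whose probability tends to zero, we count only sites that are not open as bad.

We use Theorem 1.1(a) of Ref. [10]. It gives an integer-valued process $S_j$, with $S_0=0$ and steps $\pm1$, such that
$$P(S_{j+m}=a\mid S_0,\dots,S_j)\le Cm^{-3/4}\quad\text{for all }a,\ j\ge0,\ m\ge1 .$$

Put $L'=L/(\Lambda\xi)$. Take a site $x$ within $L'/4$ of the center of the box, and $y=x+(n,m_1,m_2)$ with
$$L'/200\le n\le L'/100,\qquad 3n\le m_1\le4n,\qquad 0\le m_2\le n .$$
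There are at least $cL'^6$ such pairs. Using two independent copies $S^1,S^2$, and reflecting at the midpoint as in Ref. [11], define the *skeleton*
$$x+\Big(j,\ \lfloor jm_1/n\rfloor+S^1_{\min(j,n-j)},\ \lfloor jm_2/n\rfloor+S^2_{\min(j,n-j)}\Big),\qquad0\le j\le n .$$

Let $D_j$ be the sup-distance between two independent skeletons in layer $j$. For $j+m\le n/2$, the conditional mean of $2^{-D_{j+m}}$, given the layers up to $j$, is at most $Cm^{-3/2}$. This is summable in $m$. Expanding the exponential gives an absolute $\theta_0>0$ such that
$$E\exp\Big(\theta_0\sum_j2^{-D_j}\Big)\le2.\tag{10}$$

Apply Lemma 7 twice. First raise the second coordinate to avoid weak columns. Its increments then lie between $1$ and $6$. Next raise the third coordinate to avoid bad sites on the resulting surface. With probability at least $1-C\delta$, both lifts satisfy Lemma 7(a). For a typical realization, the result is then a layered path from $x$ to $y$ through rich interior sites. We call such a skeleton *acceptable*.

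Two lifted paths can meet in layer $j$ only if one of their four lifts is at least $D_j$. Put $\theta=\ln(1+\Delta/M)$, and choose $M$ large and $\delta$ small so that $4\theta+C\delta\le\theta_0$. Hölder's inequality, Lemma 7(b) and (10) give
$$E(1+\Delta/M)^{|p\cap p'|}\le2,$$
where the mean is over the skeletons, the gas and the disorder.

Use the skeleton law conditioned on being acceptable, and decrease $\delta$ if needed. By Markov's inequality, $\Theta_{xy}\le C/\varepsilon$ with joint probability at least $1-\varepsilon/3$ for large $L$. So, with disorder probability at least $1-\varepsilon$, the mean of $E[1/\Theta_{xy}]$ over our pairs is at least $c\varepsilon$. Since $\Gamma_1\ge0$, Lemma 6 gives
$$f_L\ge c\,L^{-6}L'^6\xi^6\,\varepsilon=c\,\varepsilon\,\Lambda^{-6}.$$
The parameters were chosen in the order $\kappa,\tau,(M,\delta),\Lambda,B,t_0,t,\vartheta,M_1$, and then $\sigma$. None depends on $L$. This proves (ii). ∎

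We finally compare the law with Ref. [2]. Suppose three independent translation-invariant families each cover a fraction $v/3$ of the plane. Then $1-\phi=(1-v/3)^3$, and the limiting ratio is $(1-v/3)^{-2}$. The table lists this value and the published fixed-exponent estimates.

| System | $\rho\sigma^3$ | $d/\xi_h$ | $v$ | Limiting law | Ref. [2] |
|---|---|---|---|---|---|
| I | $1.07\times10^{-2}$ | 0.52 | 0.128 | 1.09 | $1.02\pm0.05$ |
| II | $1.07\times10^{-2}$ | 0.78 | 0.128 | 1.09 | $1.15\pm0.05$ |
| III | $1.07\times10^{-2}$ | 0.78 | 0.33 | 1.26 | $1.15\pm0.20$ |
| IV | $1.07\times10^{-5}$ | 0.25 | 0.128 | 1.09 | $1.17\pm0.05$ |

All four geometries are on the scale of the healing length, and all agree with the law within two error bars. The comparison is only indicative. Our threshold on $\rho\sigma^3$ is not explicit, and we have not checked (H1)–(H3) for the disk ensemble used in Ref. [2].

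The threshold also depends on the geometry. So the theorem does not conflict with a reduction of $T_c$, or with localization, at a fixed gas parameter [3–5]. It concerns condensation, and it does not determine the superfluid density or the critical exponents.

In conclusion, random hard cylinders on the scale of the healing length affect the dilute-limit condensation temperature only through the volume they exclude. Once the thermal cloud is saturated, rare large pores fill, and exchange between them establishes long-range order.
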